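# Model checks for regressions with up to $n/\log n$ parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the number $d$ of parameters is fixed, residual-based checks of a regression model can have a simple null limit and detect departures of size $n^{-1/2}$. For a nonlinear model with growing $d$, estimating the parameters can bias the usual statistics by an amount of order $d/\sqrt n$. This paper shows that, for analytic index models, the true limit on $d$ is of order $n/\log n$. The method is to refit the model with random complex weights whose mean is one and whose higher powers have mean zero. Given rough preliminary fitted indices, the resulting tests behave as they do in fixed dimension whenever $d\le cn/\log n$. They have a standard normal null limit, unchanged root-$n$ local power, and the classical detection rate for oscillating alternatives. The design is unknown, the errors may be heteroscedastic, and no sparsity is assumed. Conversely, when $d\ge Cn/\log n$, there is a model in the same class for which no test detects a departure of size $n^{-\epsilon}$, even in a known direction. As a by-product, linear functions of the regression parameter can be estimated at the root-$n$ rate in the same range of $d$.

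## 1 Introduction

Let $Y$ be a scalar response and $X$ a covariate, observed in $n$ independent pairs. A parametric regression model states that

$$Y=g(X,\theta)+\varepsilon,\qquad E(\varepsilon\mid X)=0,\qquad \theta\in\mathbb R^d, \tag{1}$$

with $g$ known. Inference based on (1) relies on this form being right, so the model has to be checked.

Two families of checks are in common use. Local smoothing tests (Härdle and Mammen, 1993; Zheng, 1996) respond well to oscillating departures. Global smoothing tests (Bierens, 1982; Stute, 1997) detect fixed directions at the rate $n^{-1/2}$. Guo, Wang and Zhu (2016) used dimension reduction to weaken the effect of many covariates. Li, Zhu and Zhu (2019) combined a moment test with a local smoothing test. Following their aims, a good procedure should offer

- (a) a tabulated null limit;
- (b) power against local alternatives of size $n^{-1/2}$;
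- (c) sensitivity to oscillating alternatives that survives in high dimension.

The theory of Li, Zhu and Zhu keeps $d$ fixed. However, a model with many covariates usually has many parameters. Tests for diverging $d$ have been developed by Tan and Zhu (2019), Tan, Guo and Zhu (2025) and Hu, Li and Xia (2026). They use plug-in residuals, and the growth conditions known to us for such tests are of the type $d=o(n^{1/3})$ or stronger, up to logarithms. For sparse generalized linear models, Janková et al. (2020) need fewer than about $\sqrt n$ active parameters. Much larger $d$ can be handled when the null model is linear, or for certain models with Gaussian covariates (Sur and Candès, 2019). For nonlinear models with an unknown design, the question is how large $d$ can be before (a)–(c) become impossible.

The obstacle is bias, and there is a literature on removing it. The jackknife extends root-$n$ inference for Z-estimators to $d=o(n^{2/3})$ (Lin et al., 2024). Corrections of any fixed order come from higher-order influence functions (Robins et al., 2008), the iterated bootstrap (Koltchinskii and Zhilova, 2021), and higher-order orthogonal scores in likelihood models (Bonhomme, Jochmans and Weidner, 2024). Chang and Kuchibhotla (2026) reach $d\log^2n=o(n)$ for smooth functions of a mean, including linear projection parameters.

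This paper answers the question for analytic index models. The upper bound uses a weighted bootstrap with complex weights, which removes the bias of every order at once. It needs only a slowly growing number of refits, and their imaginary parts supply the standard error. A lower bound shows that the resulting range $d\lesssim n/\log n$ cannot be enlarged.

Complex noise has been used before to cancel Gaussian measurement error of known variance (Stefanski, 1989; Novick and Stefanski, 2002). The weights used here need no knowledge of the error law. To our knowledge, these weights, their analysis and the threshold for model checking are new.

Section 2 constructs the tests. Section 3 gives the main expansion. Section 4 states the null limits, the power and the lower bound. Section 5 discusses limitations. The conditions and all proofs are in the Appendix.

## 2 The test statistic construction

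### 2.1 The hypotheses

We consider models of the form

$$g(x,\theta)=G\{x,B(x)^\top\theta\},$$

where $B(x)$ is a known $d\times k$ matrix and $G(x,\cdot)$ is a known analytic function. The number $k$ of indices is fixed, while $d$, the model and the distribution $P$ of $Z=(X,Y)$ may change with $n$. This covers parametric single-index and multi-index models, nonlinear models with many fixed effects, and, with $B=I$, every analytic model of fixed dimension. The hypotheses are

$$H_0:\ E(Y\mid X)=g(X,\theta_0)\ \text{ for some }\theta_0,\qquad H_1:\ H_0\text{ is false}.$$

Let $\theta^*$ be the population least squares parameter, which equals $\theta_0$ under $H_0$. Write $\nabla$ for differentiation in the index $u$, and put

$$u^*=B^\top\theta^*,\qquad \eta=Y-g(X,\theta^*),\qquad \dot g=B\nabla G(X,u^*),$$
$$H=E\{\dot g\dot g^\top-\eta B\nabla^2G(X,u^*)B^\top\}.$$

For a weight function $w$ with $\|w\|^2=Ew(X)^2<\infty$, define

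$$\psi(w)=E\{w(X)\eta\},\qquad \tilde w=w-\dot g^\top H^{-1}E(w\dot g),\qquad \sigma^2(w)=E(\tilde w^2\eta^2).$$

Under $H_0$, $\psi(w)=0$ for every $w$.

### 2.2 A brief review of the plug-in bias

This subsection is motivation only. Let $\delta$ be the error of the least squares estimator. The Taylor expansion of the usual statistic, $n^{-1/2}$ times the weighted sum of residuals, contains a term $\sqrt n\,\delta^\top A\delta$. Since $E\delta\delta^\top$ is of order $I/n$, this term can have mean of order $d/\sqrt n$. Removing it exposes a term of order $\sqrt n(d/n)^2$, and so on.

All these terms arise because one observation is multiplied by itself. They should disappear if each observation carries a weight whose square and higher powers have mean zero. No real weight of mean one has this property, but a complex weight can.

### 2.3 The complex-weighted tests

Let $\omega=2\exp(\mathrm i\alpha)$, where $\alpha$ has density $(1+\cos\alpha)/(2\pi)$ on $[-\pi,\pi]$. Then

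$$|\omega|=2,\qquad E\omega=1,\qquad E\omega^j=0\quad(j\ge2). \tag{2}$$

Consequently $\operatorname{Var}(\operatorname{Re}\omega)=1$ and $E(\operatorname{Im}\omega)^2=2$. Moreover, for every $F$ holomorphic on a neighbourhood of $\{|s|\le2\}$,

$$EF(\omega)=F(0)+F'(0). \tag{3}$$

Let $\rho(z,u)=\nabla G(x,u)\{y-G(x,u)\}$ and $B_i=B(X_i)$. Let $\tilde u_i$ be preliminary estimates of $u^*(X_i)$, accurate to within a small number $r$ (Condition 5). Choose $N\le n$ with $N\to\infty$. For $b=1,\dots,N$, draw independent copies $\omega_{1b},\dots,\omega_{nb}$ of $\omega$. Let $\hat\theta_b\in\mathbb C^d$ solve

$$\sum_{i=1}^n\omega_{ib}B_i\,\rho(Z_i,B_i^\top\theta)=0\qquad\text{subject to}\qquad\max_i|B_i^\top\theta-\tilde u_i|\le2r. \tag{4}$$

If some replicate has no unique solution, the test does not reject. Define

$$U_b(w)=\frac1{\sqrt n}\sum_{i=1}^n\omega_{ib}\,w(X_i)\{Y_i-g(X_i,\hat\theta_b)\},\qquad \bar U(w)=\frac1N\sum_{b=1}^N\operatorname{Re}U_b(w).$$

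The moment statistic is

$$T_n(w)=\bar U(w)\Big/\Big[\frac1{2N}\sum_{b=1}^N\{\operatorname{Im}U_b(w)\}^2\Big]^{1/2}.$$

For oscillating alternatives, take features $h=(h_1,\dots,h_M)^\top$, such as splines, and split the data in two. For ease of notation, let each half have size $n$. From the first half compute

$$\hat w=\sum_{m=1}^M n^{-1/2}\bar U(h_m)\,h_m.$$

From the second half, with new weights, compute $T_n^{\rm loc}=T_n(\hat w)$, and reject for large values. Learning the weight from separate data follows Janková et al. (2020) and Kim and Ramdas (2024).

## 3 Estimation with complex weights

Conditions 1–5 of the Appendix involve one constant $K$. The following expansion is the main result.

**Theorem 1.** There are positive constants $r_0,c,C$, depending only on $(K,k)$, with the following property. Suppose that Conditions 1–5 hold with $r\le r_0$ and that

$$d\log n\le cr^2n. \tag{5}$$

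Then, for all large $n$, there is an event $\Omega_n$ with $\mathbb P(\Omega_n)\to1$ on which (4) has a unique solution for every $b$. For every $w$ with $\|w\|<\infty$, every $v\in\mathbb R^d$ and every $b$,

$$U_b(w)+\sqrt n\,v^\top(\hat\theta_b-\theta^*)=\frac1{\sqrt n}\sum_{i=1}^n\omega_{ib}I(Z_i)+R_b,$$

where $I=(\tilde w+v^\top H^{-1}\dot g)\eta$ and

$$E\big(|R_b|^21_{\Omega_n}\big)\le C\,\frac dn\,(\|w\|+|v|)^2.$$

The event $\Omega_n$ does not depend on $w$ or $v$.

**Remark 1.** The theorem holds under both hypotheses, and $r$ may be a fixed constant. Taking $w=0$ shows that $N^{-1}\sum_b\operatorname{Re}v^\top\hat\theta_b$ is asymptotically linear with the classical influence function. Summing the bound over coordinates extends it to weights with values in a Hilbert space. It therefore applies to the processes behind integrated conditional moment tests.

**Remark 2.** The root in (4) is easy to compute. Let $\tilde J=-\sum_i\omega_{ib}B_i\nabla\rho(Z_i,\tilde u_i)B_i^\top$. Repeatedly add to $\theta$ the product of $\tilde J^{-1}$ and the left side of (4), then project onto the convex constraint set. On $\Omega_n$, each iteration at least halves the distance to the root, as shown in Appendix B.5.

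## 4 Asymptotic properties

### 4.1 Asymptotics under different hypotheses

In Theorems 2 and 3 the assumptions of Theorem 1 are in force, and $w$ and $h$ may depend on $n$.

**Theorem 2.**

1. Suppose that $0<\|w\|=O\{\sigma(w)\}$, $E(\tilde w\eta)^4=o\{n\sigma^4(w)\}$ and $\sqrt n\,\psi(w)/\sigma(w)\to\kappa\in\mathbb R$. Then $T_n(w)\to N(\kappa,1)$ in distribution. In particular, $T_n(w)^2\to\chi^2_1$ under $H_0$.
2. Suppose that $E(Y\mid X)=g(X,\theta_0)+n^{-1/2}\ell(X)$, with $|\ell|\le K$ and $|\theta^*-\theta_0|\le Kn^{-1/2}$. Then
$$\sqrt n\,\psi(w)=E(\tilde w\ell)+O\big(\|w\|\sqrt{d/n}\big).$$
3. If $\sqrt n\,\psi(w)/\|w\|\to\infty$, then $T_n(w)\to\infty$ in probability.

For homoscedastic errors, the null variance $\sigma^2(w)$ and the shift $E(\tilde w\ell)$ are those obtained for fixed $d$ by Li, Zhu and Zhu (2019). Thus there is no first-order loss of local power anywhere in the range (5).

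**Theorem 3.** Suppose that $\|E(hh^\top)\|\le K$, and put $\beta=E(h\eta)\in\mathbb R^M$.

1. Under $H_0$, suppose that $M=o(n)$, $|h(X)|^2\le KM$, and $\sigma(a^\top h)\ge|a|/K$ for all $a\in\mathbb R^M$. Then $T_n^{\rm loc}\to N(0,1)$ in distribution.
2. If $n|\beta|^2/\sqrt M\to\infty$, then $T_n^{\rm loc}\to\infty$ in probability.

**Remark 3.** The detection threshold in Theorem 3 does not involve $d$. For example, let the departure $f=E(\eta\mid X)$ lie in a Hölder ball of smoothness $s>q/4$ in $q$ given covariates. Let these covariates have a density on a cube that is bounded above and below. With $M\asymp n^{2q/(4s+q)}$ normalized B-splines, the test is consistent once $\|f\|\gg n^{-2s/(4s+q)}$. This is the minimax rate for fixed $d$ (Guerre and Lavergne, 2002).

### 4.2 The limit on the number of parameters

Consider the covariate $x=(j,s)$, with a stratum label $j\in\{1,\dots,d\}$ and a number $s\ge0$. Let $e_j$ be the $j$th unit vector, and take the model

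$$B(x)=\sqrt d\,e_j,\qquad G(x,u)=\frac u2+\frac{\exp(-s)\sin(su)}4. \tag{6}$$

**Theorem 4.** Fix $\epsilon\in(0,1/2)$ and $r\in(0,1]$. There is a constant $C$ with the following property. If $d\ge Cn/\log n$, then for all large $n$ there are families $\mathcal P_0$ and $\mathcal P_1$ of distributions, with a common known design, such that:

1. All members satisfy Conditions 1–5 for model (6), with $K=5$ and $\tilde u_i=0$.
2. The members of $\mathcal P_0$ satisfy $H_0$.
3. With $w=1\{s>0\}$ and a common $\delta_n$, the members of $\mathcal P_1$ satisfy $E(Y\mid X)=g(X,\theta)+\delta_nw(X)$ and $\psi(w)\ge n^{-\epsilon}$.
4. Every sequence of tests $\phi_n$ satisfies
$$\sup_{\mathcal P_0}E\phi_n+\sup_{\mathcal P_1}E(1-\phi_n)\ge1-o(1).$$

**Remark 4.** Under (5), Theorem 2 detects every departure with $\psi(w)\gg n^{-1/2}\|w\|$. Theorem 4 says that, after $d$ is multiplied by a constant, a departure of size $n^{-\epsilon}$ can be invisible. So $n/\log n$ is the exact order of the threshold for this class, logarithm included.

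## 5 Discussions

Properties (a)–(c) are attainable with $d$ of order $n/\log n$, far beyond the point where plug-in residuals fail. Several limits of the results should be kept in view.

The model must be analytic in its indices, so links with kinks are not covered. Preliminary indices are needed to select the root in (4), although the expansion does not depend on them. The lower bound concerns the class, and particular models, such as the linear one, permit larger $d$. The constant $c$ has not been optimized, and no simulations are reported, so the finite-sample behaviour remains to be studied.

The constants $c$ and $C$ do not meet. It would be of interest to find the exact separation rate for $n/\log n\lesssim d\lesssim n$.

## Appendix

### A. Regularity conditions

Here $K\ge1$ does not depend on $n$. We write $|\cdot|$ for the Euclidean norm of a real or complex vector and $\|\cdot\|$ for the operator norm of a matrix.

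**Condition 1.** $\|B(x)\|^2\le Kd$ for all $x$, and $\|E(BB^\top)\|\le K$.

**Condition 2.** $E(\dot g\eta)=0$ and $E\{\exp(|\eta|/K)\mid X\}\le K$.

**Condition 3.** For each $x$, $G(x,\cdot)$ extends holomorphically to $\{u\in\mathbb C^k:|u-u^*(x)|<1/K\}$, and $|G(x,u)-G(x,u^*)|\le K$ there.

**Condition 4.** $H$ is invertible and $\|H^{-1}\|\le K$.

**Condition 5.** The statistics $\tilde u_i$ satisfy $\mathbb P\{\max_{i\le n}|\tilde u_i-u^*(X_i)|\le r\}\to1$.

Condition 1 bounds the leverage. It need only hold after a linear change of parameter, since the statistics are invariant under such changes. Conditions 2 and 4 are the usual first-order, tail and Hessian conditions. Condition 3 holds for the logistic and probit links, and for the exponential link when the true index is bounded.

Condition 5 is mild. Suppose that the columns of $B(X)$ are sub-Gaussian with bounded norm and that $d\log n=o(n)$. Suppose also that an estimator with error $O_p(\sqrt{d/n})$ is available, which is the standard rate for least squares and quasi-likelihood. Compute it on each half of the data and use it to predict the indices of the other half. The largest error is then $O_p(\sqrt{d\log n/n})=o_p(1)$.

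### B. Proofs

Constants $C$ and $c_1$ depend only on $(K,k)$ and may change from line to line. The constant $c$ in (5) is chosen last, and $n$ is large. Transposes never involve complex conjugation. In B.1–B.5 we fix a replicate and drop the subscript $b$.

The proof of Theorem 1 moves from $P$ to the weighted empirical measure, one observation at a time. By (3), the root and the statistic are almost martingales along this path.

#### B.1 Roots of weighted equations

Put $\bar\eta=1+|\eta|$. By Condition 3 and Cauchy's estimates, $\rho(z,\cdot)$ and its first two derivatives are bounded by $C\bar\eta$ on $|u-u^*|\le1/(2K)$. For a complex measure $\mu$ with total variation measure $|\mu|$, let

$$S(\mu,\theta)=\int B\rho(z,B^\top\theta)\,d\mu,\qquad J(\mu,\theta)=-\int B\nabla\rho(z,B^\top\theta)B^\top d\mu.$$

The matrix $J=-\partial S/\partial\theta^\top$ is symmetric, $S(P,\theta^*)=0$, and $J(P,\theta^*)=H$. Say that $\theta$ is *$a$-close* on a set if $|B^\top(\theta-\theta^*)|\le a$ there.

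Fix $C_1\ge1+\|E(\bar\eta BB^\top)\|$. Call $\mu$ *regular* if

$$\Big\|\int\bar\eta BB^\top d|\mu|\Big\|\le4C_1,\qquad\|J(\mu,\theta^*)-H\|\le\frac1{4K}.$$

For regular $\mu$, moving each index at most $4r$ away from $u^*$ changes $J$ by at most $Cr$. Choose $r_0\le1/(8K)$ so that this change is at most $1/(8K)$.

**Lemma 1.** Let $\mu$ be regular and carried by a set $\mathcal Z$.

1. On the convex set of $\theta$ that are $4r$-close on $\mathcal Z$, the map $S(\mu,\cdot)$ is injective and $\|J(\mu,\theta)^{-1}\|\le2K$.
2. If $\theta$ is $3r$-close on $\mathcal Z$ and $|S(\mu,\theta)|\le r/(2K\sqrt{Kd})$, then $S(\mu,\cdot)$ has a zero $\theta'$ with $|\theta'-\theta|\le2K|S(\mu,\theta)|$.
3. If the assumptions of part 2 hold for $\mu=\nu+s\delta_z$ for all $s$ in a disc, then $\theta'$ is holomorphic in $s$.

*Proof.* On the convex set, $\|J-H\|\le1/(2K)$. Hence $\|J^{-1}\|\le2K$, and the map $\theta'\mapsto\theta'+H^{-1}S(\mu,\theta')$ is $\tfrac12$-Lipschitz. This gives part 1.

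In part 2, the convex set contains the ball of radius $r/\sqrt{Kd}$ about $\theta$. The map moves the centre by at most $K|S(\mu,\theta)|$, which is at most half the radius. Its iterates therefore converge to a zero within the stated distance. In part 3, the iterates are holomorphic in $s$ and converge uniformly. ∎

#### B.2 The interpolating path

Let $\mathcal F_t$ be generated by $(Z_i,\omega_i)$, $i\le t$, and let $E_t$ denote the corresponding conditional expectation. Choose $C_0$ so that

$$E[\bar\eta^21\{\bar\eta>C_0\log n\}\mid X]\le n^{-30}.$$

Start with $\mu_0=P_0=P$, $\vartheta_0=\theta^*$, and $\mathcal Z_0$ the whole sample space. Given $\vartheta_{t-1}$, define

$$\mathcal Z_t=\{z\in\mathcal Z_{t-1}:\ \bar\eta\le C_0\log n,\ |B^\top(\vartheta_{t-1}-\theta^*)|\le r\},$$

and let $P_t$ be the restriction of $P$ to $\mathcal Z_t$. Let $\mathcal A_0$ be the sure event. For $1\le t\le n+1$, let $\mathcal A_t\in\mathcal F_{t-1}$ be the event that $\mathcal A_{t-1}$ holds and

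- (A1) $Z_1,\dots,Z_{t-1}\in\mathcal Z_t$;
- (A2) $P(\mathcal Z_t^c)\le n^{-10}$;
- (A3) $\|n^{-1}\sum_{i<t}\bar\eta_iB_iB_i^\top\|\le C_1$ and $\|n^{-1}\sum_{i<t}\{\omega_iJ(\delta_{Z_i},\theta^*)-H\}\|\le1/(8K)$.

On $\mathcal A_t$, for $t\le n$, put

$$\nu_t=\frac1n\sum_{i<t}\omega_i\delta_{Z_i}+\Big(1-\frac tn\Big)P_t,\qquad\mu_t=\nu_t+\frac{\omega_t}n1\{Z_t\in\mathcal Z_t\}\,\delta_{Z_t}.$$

By (A1),

$$\sigma_t:=\mu_{t-1}-\nu_t=\frac1nP_t+\Big(1-\frac{t-1}n\Big)(P_{t-1}-P_t), \tag{7}$$

and the last measure has mass at most $n^{-10}$.

By (A2) and (A3), $\nu_t$ is regular, with room to spare in both inequalities. Adding $s\delta_z$, with $z\in\mathcal Z_t$ and $|s|\le3/n$, changes the two matrices by at most $Cd\log n/n$. By (5), $\nu_t+s\delta_z$ is regular too.

Assume inductively that $S(\mu_{t-1},\vartheta_{t-1})=0$ and that $\vartheta_{t-1}$ is $2r$-close on $\mathcal Z_{t-1}$. Then

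$$|S(\nu_t,\vartheta_{t-1})|=|S(\sigma_t,\vartheta_{t-1})|\le C/n,$$

so Lemma 1 gives a zero $\vartheta_t^\circ$ of $S(\nu_t,\cdot)$. Next,

$$|S(\nu_t+s\delta_z,\vartheta_t^\circ)|\le C|s|\sqrt d\,\bar\eta(z),$$

so Lemma 1 and (5) give a zero $\vartheta(s,z)$ of $S(\nu_t+s\delta_z,\cdot)$ that is holomorphic in $|s|<3/n$.

Set $\vartheta_t=\vartheta(\omega_t/n,Z_t)$ if $Z_t\in\mathcal Z_t$, and $\vartheta_t=\vartheta_t^\circ$ otherwise. With $D_t=\vartheta_t-\vartheta_t^\circ$,

$$|\vartheta_t^\circ-\vartheta_{t-1}|\le\frac Cn,\qquad|D_t|\le\frac{C\sqrt d\,\bar\eta_t}n1\{Z_t\in\mathcal Z_t\}. \tag{8}$$

One step therefore moves every index by at most $Cd\log n/n\le r/4$, which completes the induction.

Off $\mathcal A_t$, freeze the path by setting $\mu_t=\mu_{t-1}$ and $\vartheta_t=\vartheta_t^\circ=\vartheta_{t-1}$.

#### B.3 A single step

Let $\varphi(z,\cdot)$ be holomorphic. Suppose that it and its first two derivatives are bounded by $Cm(x)\bar\eta$ on $|u-u^*|\le1/(2K)$, where $m\in L^2(P)$. For a vector $v$, put

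$$\Psi(\mu,\theta)=v^\top\theta+\int\varphi(z,B^\top\theta)\,d\mu,\qquad\Psi_t=\Psi(\mu_t,\vartheta_t),\qquad\Psi_t^\circ=\Psi(\nu_t,\vartheta_t^\circ).$$

On $\mathcal A_t$ define the following $\mathcal F_{t-1}$-measurable objects:

$$\gamma_t=v+\int B\nabla\varphi(z,B^\top\vartheta_t^\circ)\,d\nu_t,\qquad v_t=J(\nu_t,\vartheta_t^\circ)^{-1}\gamma_t,$$
$$\varphi_t=\varphi+v_t^\top B\rho,\qquad I_t(z)=\varphi_t(z,B^\top\vartheta_t^\circ),\qquad m_t=m+|B^\top v_t|,$$
$$d\lambda_t=\bar\eta\,d|\nu_t|,\qquad W_t^2=\int m_t^2\,d(\lambda_t+P).$$

**Lemma 2.** On $\mathcal A_t$:

1. $|E_{t-1}\Psi_t-\Psi_{t-1}|\le C\sqrt d\,W_t/n^2$.
2. $\sup_{|v|=1}E_{t-1}[\exp\{\bar\eta_t/(2K)\}\,|v^\top D_t|^2]\le C/n^2$.
3. $\Psi_t-\Psi_t^\circ=n^{-1}\omega_tI_t(Z_t)1\{Z_t\in\mathcal Z_t\}+Q_t$, where $E_{t-1}|Q_t|^2\le Cd^2W_t^2/n^4$.

*Proof.* Replacing $\varphi$ by $\varphi_t$ does not change $\Psi(\mu,\theta)$ when $S(\mu,\theta)=0$. After this replacement, $\Psi(\nu_t,\cdot)$ has zero gradient at $\vartheta_t^\circ$. Let $\vartheta_t^\circ+\delta$ be one of the zeros constructed above, for the measure $\nu_t+\sigma$. Taylor's formula gives

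$$\Big|\Psi(\nu_t+\sigma,\vartheta_t^\circ+\delta)-\Psi_t^\circ-\int I_t\,d\sigma\Big|\le C\int m_t|B^\top\delta|^2d\lambda_t+C\int m_t\bar\eta|B^\top\delta|\,d|\sigma|. \tag{9}$$

Also, by regularity,

$$\int|B^\top\delta|^2d\lambda_t\le C|\delta|^2. \tag{10}$$

*Part 1.* Take $\sigma=\sigma_t$, so that $|\delta|\le C/n$. Use $|B^\top\delta|\le\sqrt{Kd}\,|\delta|$, (7), (10) and the Cauchy–Schwarz inequality in (9). This gives

$$\Psi_{t-1}-\Psi_t^\circ=\frac1n\int I_t\,dP_t+O(\sqrt d\,W_t/n^2).$$

For $z\in\mathcal Z_t$, the function $F(s)=\Psi\{\nu_t+s\delta_z,\vartheta(s,z)\}$ is holomorphic in $|s|<3/n$. By (9), $F'(0)=I_t(z)$. Apply (3) to $\omega_t$ and then integrate over $Z_t$. We obtain the exact identity

$$E_{t-1}\Psi_t-\Psi_t^\circ=\frac1n\int I_t\,dP_t.$$

Subtracting the two displays proves part 1.

*Parts 2 and 3.* Let $Q_t$ be the remainder in part 3. It vanishes if $Z_t\notin\mathcal Z_t$. Otherwise, apply (9) with $\sigma=\omega_t\delta_{Z_t}/n$. By (8), (10) and the Cauchy–Schwarz inequality,

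$$|Q_t|^2\le\frac{Cd\,\bar\eta_t^2}{n^2}\int m_t^2|B^\top D_t|^2d\lambda_t+\frac{Cd^2}{n^4}\,\bar\eta_t^4\,m_t(X_t)^2. \tag{11}$$

Let $V$ be the supremum in part 2, which is finite by (8). For each fixed $z$, Condition 1 gives

$$E_{t-1}[\exp\{\bar\eta_t/(2K)\}\,|B(z)^\top D_t|^2]\le CdV. \tag{12}$$

First take $\varphi=0$, $m=0$ and $|v|=1$. Then $\Psi_t-\Psi_t^\circ=v^\top D_t$, $|v_t|\le2K$ and $W_t\le C$. In the first term of (11), use $\bar\eta_t\le C_0\log n$ and then (12). In the second term, and in the leading term $\omega_tI_t/n$, use Condition 2. The result is

$$V\le\frac C{n^2}+C\Big(\frac{d\log n}n\Big)^2V.$$

By (5), the coefficient of $V$ on the right is at most $1/2$. This proves part 2.

For general $\varphi$ and $v$, use instead $\bar\eta_t^2\le C\exp\{\bar\eta_t/(2K)\}$ in the first term of (11). Then (12) and part 2 give part 3. ∎

#### B.4 The path stays close

**Lemma 3.** For $0\le i\le t\le n$ and any $\mathcal F_i$-measurable point $z$,

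$$\mathbb P\Big\{\max_{i\le l\le n}|B(z)^\top(\vartheta_l-\vartheta_i)|>\frac r4\ \Big|\ \mathcal F_i\Big\}\le n^{-30},\qquad E_i|B(z)^\top(\vartheta_t-\vartheta_i)|^2\le\frac{Cd}n.$$

Moreover, $\mathbb P(\mathcal A_{n+1}^c)\le n^{-10}$.

*Proof.* Let $v$ be a column of $B(z)$, so that $|v|^2\le Kd$. For $l>i$, Lemma 2(1) with $\varphi=0$ gives

$$v^\top(\vartheta_l-\vartheta_{l-1})=v^\top(D_l-E_{l-1}D_l)+O(d/n^2).$$

By Lemma 2(2), the martingale differences have conditional second moments at most $Cd/n^2$. This gives the second-moment bound.

Let $\xi$ be the real or imaginary part of $v^\top D_l$. By (8), $|\lambda\xi|\le\bar\eta_l/(2K)$ whenever $|\lambda|\le c_1n/d$. For such $\lambda$, Lemma 2(2) gives

$$E_{l-1}\exp(\lambda\xi)\le1+\lambda E_{l-1}\xi+\lambda^2E_{l-1}\{\xi^2\exp|\lambda\xi|\}\le\exp(\lambda E_{l-1}\xi+C\lambda^2d/n^2).$$

The accumulated drift is at most $Cd/n$, which is negligible beside $r$ by (5). The maximal inequality for nonnegative supermartingales now bounds the probability in the lemma by $C\exp(-c_1r^2n/d)$. This is at most $n^{-30}$ by (5).

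It remains to check (A1)–(A3). Since the sets $\mathcal Z_t$ decrease, it suffices to check (A1) and (A2) at $t=n+1$.

*(A2).* A fixed $z$ with $\bar\eta\le C_0\log n$ lies outside $\mathcal Z_{n+1}$ with probability at most $n^{-30}$. Fubini's theorem and Markov's inequality show that (A2) fails with probability at most $2n^{-20}$.

*(A1).* For the point $Z_i$, split the path into three parts. The values $\vartheta_0,\dots,\vartheta_{i-1}$ are independent of $Z_i$. Step $i$ moves the index by at most $r/4$. After step $i$, the conditional bound just proved applies. Hence $\mathbb P(Z_i\notin\mathcal Z_{n+1})\le3n^{-30}$.

*(A3).* Treat the real and imaginary parts of $\omega_i$ separately. Each summand, before centring, has the form $A=B\Lambda B^\top$, with $\Lambda$ real symmetric and $\|\Lambda\|\le C\bar\eta$. For $j\ge2$,

$$\pm A^j\preceq(C\bar\eta)^j(Kd)^{j-1}BB^\top.$$

Conditions 1 and 2 therefore give

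$$\log E\exp(\lambda A)\preceq\lambda EA+C\lambda^2d\,I\qquad\text{for }|\lambda|\le c_1/d.$$

For independent Hermitian matrices $A_i$ and $\lambda>0$, Theorem 3.6 of Tropp (2012) states that

$$\mathbb P\Big\{\lambda_{\max}\Big(\sum_iA_i\Big)\ge x\Big\}\le\exp(-\lambda x)\operatorname{tr}\exp\Big\{\sum_i\log E\exp(\lambda A_i)\Big\}.$$

Apply this with the centring included as a deterministic summand, and take a union bound over $t$. Then (A3) fails for some $t$ with probability at most $Cnd\exp(-c_1n/d)\le n^{-20}$. ∎

#### B.5 Proof of Theorem 1

*Identification of the root.* Let $\Omega_n$ be the intersection of the event in Condition 5 with the events $\mathcal A_{n+1}$ for all $N$ replicates. By Lemma 3, $\mathbb P(\Omega_n)\to1$.

On $\Omega_n$, the measure $\mu_n=n^{-1}\sum_i\omega_i\delta_{Z_i}$ is regular, and $\vartheta_n$ is a zero of $S(\mu_n,\cdot)$ that is $r$-close on the sample. So $\vartheta_n$ solves (4). Every point of the constraint set is $3r$-close on the sample, so this solution is unique by Lemma 1.

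On the constraint set we also have $\|(\tilde J/n)^{-1}\|\le2K$ and $\|\tilde J/n-J(\mu_n,\theta)\|\le1/(4K)$. The iteration in Remark 2 is therefore $\tfrac12$-Lipschitz, and it fixes the root.

*Choice of $\varphi$.* Put $L=\|w\|+|v|$ and $a=H^{-1}\{E(w\dot g)-v\}$, so that $|a|\le CL$. Take

$$\varphi(z,u)=w(x)\{y-G(x,u)\}-a^\top B\rho(z,u),\qquad m=|w|+|B^\top a|.$$

Then $\|m\|\le CL$ and $\varphi(z,u^*)=I(z)$. The function $\Gamma(z)=B\nabla\varphi(z,u^*)$ has mean $-v$. Also $\Psi_0=v^\top\theta^*+EI$, and on $\Omega_n$

$$\Psi_n=v^\top\hat\theta+n^{-1/2}U(w).$$

*The influence function changes little along the path.* Write $\Delta_t(z)=B(z)^\top(\vartheta_t^\circ-\theta^*)$. By Lemma 3 and (8), $E|\Delta_t(z)|^2\le Cd/n$ for each fixed $z$. Splitting the path at step $i$, as in the proof of (A1), gives

$$E\{|\Delta_t(Z_i)|^2\mid Z_i\}\le C\bar\eta_i^2d/n\qquad(i<t).$$

Consequently,

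$$E\,1_{\mathcal A_t}\int m^2|\Delta_t|^2\,(d\lambda_t+\bar\eta^2dP)\le CL^2d/n. \tag{13}$$

On $\mathcal A_t$,

$$v+\int\Gamma\,d\nu_t=\frac1n\sum_{i<t}\{\omega_i\Gamma(Z_i)+v\}+\frac vn-\Big(1-\frac tn\Big)\int_{\mathcal Z_t^c}\Gamma\,dP.$$

The summands are independent and centred, with second moments at most $CdL^2$. The last integral is at most $C\sqrt d\,Ln^{-5}$ by (A2). Moreover, by (10) and the Cauchy–Schwarz inequality,

$$\Big|\gamma_t-v-\int\Gamma\,d\nu_t\Big|^2\le C\int m^2|\Delta_t|^2d\lambda_t.$$

Together with (13) and $|v_t|\le2K|\gamma_t|$, these bounds give

$$E1_{\mathcal A_t}|v_t|^2\le CL^2d/n,\qquad E1_{\mathcal A_t}W_t^2\le CL^2. \tag{14}$$

On $\mathcal Z_t$ we have $|I_t-I|\le C\bar\eta(m|\Delta_t|+|B^\top v_t|)$. The choice of $C_0$ and Lemma 3 give $E\int_{\mathcal Z_t^c}I^2dP\le CL^2n^{-30}$. Hence, by (13) and (14),

$$E\,1_{\mathcal A_t}\int|I_t1_{\mathcal Z_t}-I|^2dP\le CL^2d/n. \tag{15}$$

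*Summation.* Let $\zeta_t=1_{\mathcal A_t}\{\Psi_t-\Psi_t^\circ-\omega_tI(Z_t)/n\}$. By Lemma 2(3), (14) and (15), $E|\zeta_t|^2\le CL^2d/n^3$. For every $t$,

$$\Psi_t-\Psi_{t-1}=\frac{1_{\mathcal A_t}}n\{\omega_tI(Z_t)-EI\}+(\zeta_t-E_{t-1}\zeta_t)+(E_{t-1}\Psi_t-\Psi_{t-1}).$$

Sum over $t$. The second terms are martingale differences, so their sum has second moment at most $CL^2d/n^2$. By Lemma 2(1), (14) and Minkowski's inequality, the sum of the third terms satisfies the same bound.

On $\Omega_n$ all the indicators equal one. Multiplying by $\sqrt n$ and cancelling $\sqrt n\,EI$ from both sides proves the theorem. ∎

#### B.6 Proof of Theorem 2

Use Theorem 1 with $v=0$, so that $I=\tilde w\eta$, $EI=\psi(w)$ and $EI^2=\sigma^2(w)$. Since $d/n\to0$, we have $N^{-1}\sum_b|R_b|^2=o_p(\|w\|^2)$. The averages $N^{-1}\sum_b\operatorname{Re}\omega_{ib}$ are independent of the data, with mean one and variance $1/N$. Hence

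$$\bar U(w)=n^{-1/2}\sum_iI(Z_i)+o_p(\|w\|). \tag{16}$$

*Part 1.* Let $s_n^2=n^{-1}\sum_iI(Z_i)^2$. The fourth-moment condition gives $s_n^2/\sigma^2(w)\to1$ in probability.

Given the data, the variables $n^{-1/2}\sum_i(\operatorname{Im}\omega_{ib})I(Z_i)$ are independent across $b$. They have second moment $2s_n^2$ and fourth moment at most $Cs_n^4$. So the denominator of $T_n(w)$ equals $\sigma(w)\{1+o_p(1)\}$. Lyapunov's theorem applied to (16) completes the proof.

*Part 2.* Let $\delta=\theta_0-\theta^*$ and $f=E(\eta\mid X)$. Then

$$f=n^{-1/2}\ell+\dot g^\top\delta+O(|B^\top\delta|^2),\qquad\sup|f|\le C\sqrt{d/n}.$$

It follows that $\|H-E\dot g\dot g^\top\|\le C\sqrt{d/n}$. Therefore

$$|E(\tilde w\dot g)|=|(H-E\dot g\dot g^\top)H^{-1}E(w\dot g)|\le C\|w\|\sqrt{d/n}.$$

Also $E(|\tilde w|\,|B^\top\delta|^2)\le C\|w\|\sqrt d/n$. Substituting these bounds into $\psi(w)=E(\tilde wf)$ proves the claim.

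*Part 3.* By Theorem 1 and $\sigma(w)\le C\|w\|$, the numerator is $\sqrt n\,\psi(w)+O_p(\|w\|)$ and the denominator is $O_p(\|w\|)$. ∎

#### B.7 Proof of Theorem 3

*Part 1.* For $w=a^\top h$ with $a\ne0$, we have $\|w\|\le C|a|\le C\sigma(w)$ and $\sup\tilde w^2\le C(M+d)|a|^2$. Thus

$$E(\tilde w\eta)^4\le C(M+d)|a|^4=o\{n\sigma^4(w)\}.$$

Theorem 2(1) therefore holds along every sequence of nonzero $a$, and hence uniformly in $a$. By (16) and Lyapunov's theorem applied to $h_1$, $\hat w$ has a nonzero coefficient vector with probability tending to one. Conditioning on the first half proves the claim.

*Part 2.* Write $\hat w=\hat\beta^\top h$. For each $a\in\mathbb R^M$, Theorem 1 applied to the first half gives

$$E[1_{\Omega_n}\{a^\top(\hat\beta-\beta)\}^2]\le C|a|^2/n.$$

Take $a=\beta$, and then take the coordinate vectors. This gives

$$\psi(\hat w)=\beta^\top\hat\beta=|\beta|^2+O_p(|\beta|/\sqrt n),\qquad\|\hat w\|=O_p(|\beta|+\sqrt{M/n}).$$

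If $n|\beta|^2/\sqrt M\to\infty$, then $\sqrt n\,\psi(\hat w)/\|\hat w\|\to\infty$ in probability. Apply Theorem 2(3) conditionally on the first half. ∎

#### B.8 Proof of Theorem 4

We use two priors with matching moments, as in Lepski, Nemirovski and Spokoiny (1999) and Wu and Yang (2016).

*Construction.* Put

$$\epsilon'=\frac{\epsilon r}{8\pi},\qquad L=\lceil\epsilon'\log n\rceil,\qquad\tau=\frac{4\pi(L+2)}r,\qquad\delta=\delta_n=\frac{\exp(-\tau)}2.$$

Then $\delta\ge\tfrac12\exp(-12\pi/r)\,n^{-\epsilon/2}$ and $\tau^2\delta\to0$.

Let $j$ be uniform on $\{1,\dots,d\}$, and let $s$ be independent of $j$ and uniform on $\{0,\tau\}$. Let $Y\in\{-1,1\}$, so that its conditional law is determined by its conditional mean. The points

$$u_l=(l+\tfrac12)\pi/\tau,\qquad l=0,\dots,L+1,$$

lie in $[0,r/4]$ and satisfy $\sin(\tau u_l)=(-1)^l$.

In $\mathcal P_0$, each stratum has an index $u=u_l$ with $l$ even, and the conditional mean is $G(x,u)$. In $\mathcal P_1$, each stratum has an index $u=u_l$ with $l$ odd, and the conditional mean is $G(x,u)+\delta w(x)$. In both families,

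$$E(Y\mid X)=\frac u2+\frac\delta2\,1\{s=\tau\}. \tag{17}$$

*Verification of the conditions.* Conditions 1–3 hold with $K=5$, because $E(BB^\top)=I$, $|\eta|\le2$, and $|\exp(-s)\sin(su)|\le1$ for $|\operatorname{Im}u|\le1$. On the design, $\nabla G=\tfrac12+o(1)$ and $\nabla^2G=o(1)$ uniformly over real $u$. So $H$ is diagonal with entries $\tfrac14+o(1)$, and Condition 4 holds.

In $\mathcal P_1$, the mean squared difference between (17) and $G(x,u')$ within a stratum is

$$\frac{(u'-u)^2}8+\frac12\Big\{\frac{u'-u}2+\frac\delta2\sin(\tau u')-\frac\delta2\Big\}^2.$$

At $u'=u$ this equals $\delta^2/2$, so its minimizer $u^*$ satisfies $|u^*-u|\le2\delta$. On that interval, $\sin(\tau u')=-1+o(1)$, and therefore $u^*=u+\delta+o(\delta)$. It follows that

$$\psi(w)=\delta/4+o(\delta)\ge n^{-\epsilon}.$$

In both families $|u^*|\le r$, so Condition 5 holds with $\tilde u_i=0$.

*Indistinguishability.* Draw the indices independently across strata. Give $u_l$ probability $2^{-L}\binom{L+1}l$, using even $l$ for $\mathcal P_0$ and odd $l$ for $\mathcal P_1$. A finite difference of order $L+1$ annihilates polynomials of degree at most $L$. Hence the two priors have the same first $L$ moments.

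Given the covariates, the likelihood of a stratum containing $n_j$ observations is a polynomial of degree $n_j$ in $u$. By (17), it is the same polynomial in both families. The two mixture laws therefore coincide on the event $\max_jn_j\le L$. Finally,

$$\mathbb P\Big(\max_jn_j>L\Big)\le n\binom nL d^{-L}\le n\Big(\frac{3n}{dL}\Big)^L\le n\Big(\frac3{C\epsilon'}\Big)^L\le\frac1n,$$

provided that $C\ge(3/\epsilon')\exp(2/\epsilon')$. The two mixtures are thus within $1/n$ in total variation, which proves part 4. ∎
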